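# Kaplansky's Test Problems for Similarity: Counterexamples and Grassmannian Persistence Diagrams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Kaplansky's first and second test problems have negative answers for similarity of Hilbert space operators. For every $r\ge 1$ we construct a trace-class operator $T$ with $T^3=0$ such that the direct sums of $m$ and of $n$ copies of $T$ are similar exactly when $m\equiv n \pmod r$. The exponent $3$ is optimal. More generally, a countable monoid can be realized by similarity classes under direct sum if and only if it can be realized by idempotents over a Banach algebra, and trace-class operators with cube zero always suffice. Our invariant is defined on a subspace that we describe using orthogonal inversion, the subspace-valued Möbius inversion of Gülen, Mémoli and Wan. We apply it to the birth-death spaces of a nilpotent operator and show that one cell of the resulting diagram can store an arbitrary countable system of subspaces.

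## 1 Introduction

Kaplansky [Kap54] proposed a few test problems that any satisfactory structure theory should be able to decide. They make sense wherever there are direct sums. For bounded Hilbert space operators up to similarity, written $\sim$, the first two are the following.

- **(K1)** If $A\sim B\oplus C$ and $B\sim A\oplus D$ for some operators $C$ and $D$, is $A\sim B$?
- **(K2)** If $A\oplus A\sim B\oplus B$, is $A\sim B$?

In 1957, Kadison and Singer [KS57] answered both questions affirmatively with unitary equivalence in place of similarity. To the best of our knowledge, the similarity versions have remained open; see [MRTZ] for recent work on (K2).

For matrices, both answers are affirmative because Jordan blocks can be counted. The count is a Möbius inversion. If $T^3=0$ and $z(b,d)=\dim(\operatorname{ran}T^{3-b}\cap\ker T^d)$, then the number of blocks of size $3-b+d$ is
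$$z(b,d)-z(b-1,d)-z(b,d-1)+z(b-1,d-1).\tag{1}$$
The same formula defines persistence diagrams in topological data analysis. Additive counts of this kind cannot produce a counterexample, since the hypothesis of either problem forces them to agree on $A$ and $B$.

Gülen, Mémoli and Wan [GMW25] perform the inversion (1) on the subspaces themselves, with orthogonal complements in place of subtraction. Their *Grassmannian persistence diagram* has a canonical subspace, which we call a *cell*, wherever the classical diagram has a multiplicity. The cells retain information that their dimensions lose. For instance, they determine a finite ultrametric space.

We use their language for operators. For $T^3=0$, the cell that counts Jordan blocks of size two in finite dimensions is
$$\mathsf C(T)=\big(\overline{\operatorname{ran}T}\cap\ker T\big)\ominus\overline{\operatorname{ran}T^2}.$$
In infinite dimensions its vectors need only be limits of vectors in the range of $T$. The cost of approximating them singles out a sequence of subspaces of $\mathsf C(T)$. We show that similarities preserve these subspaces and that they can be prescribed arbitrarily. Storing a module over a dense subalgebra of a Cuntz algebra in the cell then gives an operator with
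$$T\sim T\oplus T\oplus T\qquad\text{and}\qquad T\not\sim T\oplus T.$$
The pair $A=T$, $B=T\oplus T$ refutes both (K1) and (K2).

### 1.1 Contributions and Organization of the Paper

In Section 3 we define the Grassmannian persistence diagram of an operator with cube zero and prove its functoriality. Theorem 1 reconstructs a prescribed system of subspaces from the cell $\mathsf C(T)$.

In Section 4 we use this reconstruction to turn idempotents over a Banach algebra into operators in any given Schatten class (Theorem 2).

Section 5 contains the applications.

- In Section 5.1 we settle (K1) and (K2) (Theorem 3). We also give a counterexample to (K2) that lies in all Schatten classes at once.
- In Section 5.2 we show that operators and idempotents over Banach algebras realize the same countable monoids (Theorem 4).
- In Section 5.3 we prove that the test problems have affirmative answers for the operators annihilated by a polynomial exactly when all its roots have multiplicity at most two (Theorem 5).

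Section 6 lists some questions that we do not resolve.

### 1.2 Related Work

**Affirmative Results for Operators.** Azoff [Azo95] treated the test problems for von Neumann algebras and for matrix algebras. Up to quasisimilarity, nilpotent operators have Jordan models [ADF76], and so do all bitriangular operators [DH90]. Cao, Fang and Jiang [CFJ02] related uniqueness of decompositions up to similarity to the monoid of idempotents over the commutant. Marcoux, Radjavi, Troscheit and Zhang [MRTZ] proved the conclusion of (K2) for compact $A$ under a stronger hypothesis, namely that certain square roots of $A\oplus A$ and $B\oplus B$ are similar. Our examples show that compactness does not suffice under the original hypothesis.

**Counterexamples in Other Categories.** Corner [Cor64] constructed abelian groups with $G^m\cong G^n$ exactly when $m\equiv n\pmod r$. Gowers [Gow96] refuted the analogue of (K1) for Banach spaces, and Gowers and Maurey [GM97] obtained Corner's phenomenon there using Cuntz-type relations and $K$-theory. We take from these works the strategy of first finding the phenomenon in a ring and then realizing that ring by endomorphisms. The Banach space examples depend on specially constructed norms, which are not available in our setting.

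**Systems of Subspaces.** Encoding an operator by four subspaces is classical. Enomoto and Watatani [EW06, EW09] studied systems of subspaces and representations of quivers in Hilbert space up to bounded isomorphism. Our treatment of operators with square zero rests on the classification of operator ranges due to Köthe and to Fillmore and Williams [FW71].

**Grassmannian Persistence Diagrams.** Orthogonal inversion, and its application to birth-death spaces, are taken from [GMW25], where all spaces are finite-dimensional. The approximation cost that we attach to a cell is a variant of Peetre's $K$-functional [BL76].

## 2 Preliminaries

This section fixes notation and recalls the results that we quote.

**Operators.** Hilbert spaces are complex and separable, and operators are bounded. We write $T^{(n)}$ for the direct sum of $n$ copies of $T$. Similarity classes form a commutative monoid $\mathsf{Sim}$ under $\oplus$, whose neutral element is the operator on the zero space. We call $T$ *cube-zero* if $T^3=0$.

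**Schatten Classes.** For $p>0$, the class $\mathcal S_p$ consists of the compact operators whose singular values satisfy $\|T\|_p^p:=\sum_n s_n(T)^p<\infty$. These classes increase with $p$, and $\|XTY\|_p\le\|X\|\,\|T\|_p\,\|Y\|$. For $p\le1$, the quantity $\|\cdot\|_p^p$ is subadditive and $\mathcal S_p$ is complete [McC67].

### 2.1 Idempotents

Let $R$ be a unital algebra. Idempotents $e\in M_n(R)$ and $f\in M_m(R)$ are *equivalent over $R$*, written $e\approx_R f$, if $e=ab$ and $f=ba$ for some rectangular matrices $a,b$ over $R$. The equivalence classes form a commutative monoid $V(R)$ under block sum. Its Grothendieck group is $K_0(R)$. We write $1_n$ for the identity of $M_n(R)$.

For $r\ge1$, the Cuntz algebra $\mathcal O_{r+1}$ is the $C^*$-algebra generated by elements $v_1,\dots,v_{r+1}$ with
$$v_i^*v_j=\delta_{ij}1,\qquad \sum_i v_iv_i^*=1.\tag{2}$$

**Proposition 2.1** (Cuntz [Cun81]). *The class of the unit in $K_0(\mathcal O_{r+1})$ has order exactly $r$.*

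### 2.2 Orthogonal Inversion

Let $\mathsf{Gr}(H)$ be the set of closed subspaces of $H$, ordered by inclusion, and write $U\ominus U'=U\cap U'^{\perp}$.

**Definition 2.2** (Orthogonal inversion [GMW25]). Let $P$ be a finite poset and let $\mathsf F:P\to\mathsf{Gr}(H)$ be order-preserving. Put
$$\mathsf F_{<a}:=\overline{\sum_{b<a}\mathsf F(b)},\qquad \mathsf{OI}(\mathsf F)(a):=\mathsf F(a)\ominus\mathsf F_{<a}.$$
We call $\mathsf{OI}(\mathsf F)(a)$ the *cell* of $\mathsf F$ at $a$.

By definition, there is an orthogonal decomposition
$$\mathsf F(a)=\mathsf{OI}(\mathsf F)(a)\oplus\mathsf F_{<a}.\tag{3}$$

## 3 Grassmannian Persistence Diagrams of Cube-Zero Operators

In Section 3.1 we define the diagram of an operator and show that intertwiners act on its cells. In Section 3.2 we attach a sequence of subspaces to one cell. In Section 3.3 we show that this sequence can be prescribed.

### 3.1 Construction and Functoriality

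Regard a cube-zero operator $T$ on $H$ as a persistence module $\cdots\to H\to H\to\cdots$. The ranges of its powers record how long ago a vector was born, and their kernels record when it dies.

**Definition 3.1** (Diagram of an operator). Give $\{1,2,3\}^2$ the product order. The *birth-death spaces* of $T$ are
$$\mathsf{ZB}^T(b,d):=\overline{\operatorname{ran}T^{3-b}}\cap\ker T^d.$$
The *Grassmannian persistence diagram* of $T$ is $\mathsf{OI}(\mathsf{ZB}^T)$. We write $\mathsf C(T)$ for its cell at $(2,1)$.

The only point below $(2,1)$ is $(1,1)$, and $\mathsf{ZB}^T(1,1)=\overline{\operatorname{ran}T^2}$. So this definition agrees with the formula in the introduction.

**Lemma 3.2** (Functoriality of cells). *Let $\mathsf F:P\to\mathsf{Gr}(H)$ and $\mathsf F':P\to\mathsf{Gr}(H')$ be order-preserving. Suppose that $X:H\to H'$ satisfies $X\mathsf F(a)\subseteq\mathsf F'(a)$ for all $a$, and put*
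$$X_a:=\operatorname{proj}_{\mathsf{OI}(\mathsf F')(a)}\circ X|_{\mathsf{OI}(\mathsf F)(a)}.$$
*Then $Xx-X_ax\in\mathsf F'_{<a}$ for all $x\in\mathsf{OI}(\mathsf F)(a)$. The assignment $X\mapsto X_a$ preserves identities and composition.*

*Proof.* The first claim follows from (3), since $Xx\in\mathsf F'(a)$. Identities are clearly preserved. Suppose that $X'$ maps $\mathsf F'$ into a third family $\mathsf F''$. Then $X'\mathsf F'_{<a}\subseteq\mathsf F''_{<a}$, so $X'Xx-X'X_ax\in\mathsf F''_{<a}$. Projecting onto the cell of $\mathsf F''$ at $a$ gives $(X'X)_ax=X'_aX_ax$. ∎

If $T$ and $T'$ are cube-zero and $XT=T'X$, then $X$ maps each birth-death space of $T$ into that of $T'$. We write $X_*:\mathsf C(T)\to\mathsf C(T')$ for the induced map at $(2,1)$.

### 3.2 Subspaces of a Cell

Fix, for the rest of the paper, a function $\nu:\{1,2,\dots\}\to\{0,1,2,\dots\}$ that takes every value infinitely often.

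**Definition 3.3** (Approximation cost). Let $T$ be a cube-zero operator on $H$. For $x\in\mathsf C(T)$ and $k\ge1$, put
$$\gamma^T_k(x):=\inf_{h\in H}\Big(\frac{\|h\|}{k!}+k!\,\operatorname{dist}\big(Th-x,\ \overline{\operatorname{ran}T^2}\big)\Big).$$
For $j\ge0$, let $\mathsf W_j(T)$ be the closure of
$$\Big\{x\in\mathsf C(T)\ :\ \sup_{k:\,\nu(k)=j}\gamma_k^T(x)<\infty\Big\}.$$

Each $\gamma_k^T$ is a seminorm, so $\mathsf W_j(T)$ is a closed subspace of $\mathsf C(T)$.

**Proposition 3.4** (Invariance). *Let $T,T'$ be cube-zero and let $X$ be invertible with $XT=T'X$. Then $X_*$ is invertible and $X_*\mathsf W_j(T)=\mathsf W_j(T')$ for every $j$.*

*Proof.* For $x\in\mathsf C(T)$ and $h\in H$ we have
$$T'Xh-X_*x=X(Th-x)+(Xx-X_*x).$$
The last term lies in $\overline{\operatorname{ran}T'^2}$ by Lemma 3.2, and $X$ maps $\overline{\operatorname{ran}T^2}$ into that space. Hence $\gamma_k^{T'}(X_*x)\le\|X\|\,\gamma_k^T(x)$ for every $k$, which gives $X_*\mathsf W_j(T)\subseteq\mathsf W_j(T')$. The same argument applies to $X^{-1}$, and $(X^{-1})_*=(X_*)^{-1}$ by Lemma 3.2. ∎

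### 3.3 Reconstruction

To obtain compact operators later, we present the prescribed subspaces as closures of ranges.

**Definition 3.5** (Systems). A *system* $\Sigma$ consists of Hilbert spaces $K$, $L$, $E_0,E_1,\dots$ and injective contractions
$$S_j:E_j\to K\quad(j\ge0),\qquad J:K\to L,$$
such that $S_0$ has dense range. Its *subspaces* are $W_j:=\overline{S_jE_j}\subseteq K$.

Direct sums of systems are formed termwise. An *isomorphism* $\Sigma\to\Sigma'$ consists of invertible operators $Y:K\to K'$, $Y_L:L\to L'$ and $Y_j:E_j\to E_j'$ such that
$$YS_j=S_j'Y_j,\qquad Y_LJ=J'Y,\qquad \sup_j\big(\|Y_j\|+\|Y_j^{-1}\|\big)<\infty.$$

**Definition 3.6** (Operator of a system). Given $\Sigma$, form the Hilbert direct sums
$$H_1=\bigoplus_{k\ge1}E_{\nu(k)},\qquad H_2=\bigoplus_{k\ge1}W_{\nu(k)},\qquad H_3=\bigoplus_{k\ge1}\overline{JW_{\nu(k)}}.$$
Define $T_\Sigma$ on $H=H_1\oplus K\oplus H_2\oplus H_3$ by
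$$T_\Sigma(u,x,v,w):=\Bigg(0,\ \ \sum_{k\ge1}\frac{S_{\nu(k)}u_k}{k!},\ \ \Big(\frac{S_{\nu(k)}u_k}{(k!)^2}\Big)_{k\ge1},\ \ \Big(\frac{Jv_k}{k!}\Big)_{k\ge1}\Bigg).$$

This operator is bounded, since the maps $S_j$ and $J$ are contractions and $\sum_k1/k!<\infty$.

**Theorem 1** (Reconstruction). *The operator $T=T_\Sigma$ is cube-zero. Its cells at $(3,3)$, $(2,1)$, $(2,2)$ and $(1,1)$ are $H_1$, $K$, $H_2$ and $H_3$ respectively, and its other cells are zero. Moreover,*
$$\mathsf W_j(T)=W_j\qquad\text{for every } j\ge0.$$

*Proof.* *Step 1: the cells.* We have
$$T^2(u,x,v,w)=\Big(0,0,0,\big(JS_{\nu(k)}u_k/(k!)^3\big)_k\Big).$$
Thus $T^3=0$ and $\overline{\operatorname{ran}T^2}=H_3$. Injectivity of $J$ and of the $S_j$ gives
$$\ker T=K\oplus H_3,\qquad \ker T^2=K\oplus H_2\oplus H_3.$$

For $\xi\in E_{\nu(k)}$, let $h_{k,\xi}\in H_1$ have $k!\,\xi$ in position $k$ and zeros elsewhere. Let $\iota_k$ be the inclusion of the $k$-th summand into $H_2$. Then
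$$Th_{k,\xi}=\Big(0,\ S_{\nu(k)}\xi,\ \tfrac1{k!}\,\iota_kS_{\nu(k)}\xi,\ 0\Big).\tag{4}$$
Letting $k\to\infty$ with $\nu(k)=0$ shows that $\overline{\operatorname{ran}T}$ contains $S_0E_0$, and hence $K$. By (4) it then contains $H_2$ as well. Therefore
$$\overline{\operatorname{ran}T}=K\oplus H_2\oplus H_3.$$

The birth-death spaces are thus as follows.

| | $d=1$ | $d=2$ | $d=3$ |
|---|---|---|---|
| $b=1$ | $H_3$ | $H_3$ | $H_3$ |
| $b=2$ | $K\oplus H_3$ | $K\oplus H_2\oplus H_3$ | $K\oplus H_2\oplus H_3$ |
| $b=3$ | $K\oplus H_3$ | $K\oplus H_2\oplus H_3$ | $H$ |

Orthogonal inversion of this table gives the stated cells. In particular, $\mathsf C(T)=K$.

*Step 2: $W_j\subseteq\mathsf W_j(T)$.* Let $x=S_j\xi$. For every $k$ with $\nu(k)=j$, take $h=h_{k,\xi}$ in Definition 3.3. By (4),
$$\gamma_k^T(x)\le\|\xi\|+\|x\|.$$
So $S_jE_j\subseteq\mathsf W_j(T)$, and we pass to the closure.

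*Step 3: $\mathsf W_j(T)\subseteq W_j$.* We claim that
$$\operatorname{dist}(x,W_{\nu(k)})\le\frac4k\,\gamma_k^T(x)\qquad\text{for all }x\in K,\ k\ge1.\tag{5}$$
Let $c>\gamma_k^T(x)$. Choose $h\in H$ with $\|h\|\le c\,k!$ and $\operatorname{dist}(Th-x,H_3)\le c/k!$. Let $u$ be the $H_1$-component of $h$, and put
$$y_l:=\frac{S_{\nu(l)}u_l}{l!}\in W_{\nu(l)}.$$
The components of $Th-x$ in $K$ and in $H_2$ are $\sum_ly_l-x$ and $(y_l/l!)_l$. Both have norm at most $c/k!$. Also, $\|u_l\|\le c\,k!$. Hence
$$\Big\|\sum_ly_l-x\Big\|\le\frac c{k!},\qquad \|y_l\|\le c\,\frac{l!}{k!},\qquad \|y_l\|\le c\,\frac{k!}{l!}.$$
We use the second bound for $l<k$ and the third for $l>k$. Since
$$\sum_{1\le l<k}l!\le2(k-1)!\qquad\text{and}\qquad\sum_{l>k}\frac{k!}{l!}\le\sum_{i\ge1}(k+1)^{-i}=\frac1k,$$
we obtain
$$\|x-y_k\|\le c\Big(\frac1{k!}+\frac2k+\frac1k\Big)\le\frac{4c}k.$$
This proves (5).

If $\gamma_k^T(x)$ is bounded on the infinite set $\nu^{-1}(j)$, then (5) gives $\operatorname{dist}(x,W_j)=0$. Since $W_j$ is closed, the inclusion follows. ∎

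We also need the following formal properties of the construction.

**Proposition 3.7.** *Let $\Sigma$ and $\Sigma'$ be systems.*

1. *$T_{\Sigma\oplus\Sigma'}$ is unitarily equivalent to $T_\Sigma\oplus T_{\Sigma'}$.*
2. *If $\Sigma$ and $\Sigma'$ are isomorphic, then $T_\Sigma\sim T_{\Sigma'}$.*
3. *If $0<q\le1$, $J\in\mathcal S_q$ and $\sup_j\|S_j\|_q<\infty$, then $T_\Sigma\in\mathcal S_q$.*

*Proof.* For (1), reorder the summands.

For (2), note that $Y$ maps $W_j$ onto $W_j'$ and that $Y_L$ maps $\overline{JW_j}$ onto $\overline{J'W_j'}$. Apply $Y_{\nu(k)}$ to the $k$-th summand of $H_1$, apply $Y$ to $K$ and to each summand of $H_2$, and apply $Y_L$ to each summand of $H_3$. The resulting operator is bounded and invertible, and it intertwines $T_\Sigma$ with $T_{\Sigma'}$.

For (3), subadditivity gives
$$\|T_\Sigma\|_q^q\le\sum_{k\ge1}(k!)^{-q}\big(2\|S_{\nu(k)}\|_q^q+\|J\|_q^q\big)<\infty.\qquad∎$$

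The next lemma is the classical encoding of an operator by four subspaces; see, for example, [EW06].

**Lemma 3.8.** *Let $P,P'$ be Hilbert spaces. Suppose that $Y:P\oplus P\to P'\oplus P'$ maps $P\oplus0$, $0\oplus P$ and the diagonal into the corresponding subspaces. Then $Y=Z\oplus Z$ for some $Z:P\to P'$. For operators $A$ on $P$ and $A'$ on $P'$, it maps the graph of $A$ into the graph of $A'$ if and only if $ZA=A'Z$.*

*Proof.* The first two conditions give $Y=Z\oplus Z'$, and the third gives $Z=Z'$. Finally, $Y(\xi,A\xi)=(Z\xi,ZA\xi)$. ∎

It follows that the similarity problem for cube-zero operators contains the similarity problem for all operators.

**Corollary 3.9.** *One can assign to every operator $A$ a cube-zero operator $N(A)$ so that $N(A\oplus B)\sim N(A)\oplus N(B)$, and so that $N(A)\sim N(B)$ if and only if $A\sim B$.*

*Proof.* For $A$ on $P$, take $K=L=P\oplus P$ and $J=\mathrm{id}$. Let $E_0,\dots,E_4$ be $K$, $P\oplus0$, $0\oplus P$, the diagonal and the graph of $A$. Let $E_j=0$ for $j\ge5$, and let each $S_j$ be the inclusion. Put $N(A)=T_\Sigma$.

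Proposition 3.7 gives additivity and shows that $A\sim B$ implies $N(A)\sim N(B)$. The converse follows from Proposition 3.4, Theorem 1 and Lemma 3.8. ∎

## 4 From Idempotents to Operators

In this section we store modules over an algebra in the cell $\mathsf C(T)$. The result is the following.

**Theorem 2** (Transfer). *Let $\mathfrak B$ be a unital Banach algebra, let $R\subseteq\mathfrak B$ be a countably generated subalgebra containing the unit, and let $p>0$. One can assign to every idempotent matrix $e$ over $R$ a cube-zero operator $T_e\in\mathcal S_p$ so that:*

1. *$T_{e\oplus f}\sim T_e\oplus T_f$;*
2. *if $e\approx_Rf$, then $T_e\sim T_f$;*
3. *if $T_e\sim T_f$, then $e\approx_{\mathfrak B}f$.*

*If $R$ is commutative and finitely generated, the operators $T_e$ can be chosen in $\bigcap_{q>0}\mathcal S_q$.*

We construct the required Hilbert spaces in Section 4.1 and prove the theorem in Section 4.2.

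### 4.1 Hilbert Spaces Between $R$ and $\mathfrak B$

We may assume that $\|1\|=1$. Choose generators $g_1,g_2,\dots$ of the unital algebra $R$ with $\|g_i\|\le1$. If $R$ is finitely generated, take all but finitely many of them to be zero.

Let $\mathbb W$ be the set of finite words in the positive integers, including the empty word. For $w=(i_1,\dots,i_n)$, put
$$g_w:=g_{i_1}\cdots g_{i_n},\qquad\omega(w):=3^{-(i_1+\dots+i_n)}.$$
Since $\sum_{i\ge1}3^{-i}=\frac12$, we have $\sum_w\omega(w)=2$. For $s\ge1$, the formula
$$\Phi_s(c):=\sum_{w\in\mathbb W}c_w\,\omega(w)^s\,g_w$$
therefore defines a bounded linear map $\Phi_s:\ell^2(\mathbb W)\to\mathfrak B$.

**Definition 4.1.** Let $R_s\subseteq\mathfrak B$ be the range of $\Phi_s$, with the Hilbert norm for which $\Phi_s:(\ker\Phi_s)^\perp\to R_s$ is unitary.

**Lemma 4.2.** *The spaces $R_s$ have the following properties.*

1. *$R$ is a dense subspace of $R_s$, and the inclusion $R_s\to\mathfrak B$ is continuous.*
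2. *Left and right multiplication by any element of $R$ are bounded operators on $R_s$.*
3. *If $s>t\ge1$, then $R_s\subseteq R_t$. The inclusion is a contraction, and it lies in $\mathcal S_q$ whenever $q(s-t)\ge1$.*
4. *If $R$ is commutative and finitely generated, this inclusion lies in $\mathcal S_q$ for every $q>0$.*

*Proof.* (1) The image under $\Phi_s$ of the finitely supported sequences is $R$. Also, $\|\xi\|_{\mathfrak B}\le2\|\xi\|_{R_s}$ for $\xi\in R_s$.

(2) Let $U_i$ be the isometry of $\ell^2(\mathbb W)$ that prefixes the letter $i$ to each word. Then $g_i\Phi_s(c)=3^{is}\Phi_s(U_ic)$, so left multiplication by $g_i$ has norm at most $3^{is}$ on $R_s$. For right multiplication, append the letter instead. Every element of $R$ is a noncommutative polynomial in the $g_i$.

(3) Let $\Delta$ be the diagonal operator on $\ell^2(\mathbb W)$ with entries $\omega(w)^{s-t}$. Then $\Phi_s=\Phi_t\Delta$, so the inclusion factors as
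$$R_s\cong(\ker\Phi_s)^\perp\xrightarrow{\ \Delta\ }\ell^2(\mathbb W)\xrightarrow{\ \Phi_t\ }R_t.$$
All these maps are contractions. If $q(s-t)\ge1$, then $\|\Delta\|_q^q\le\sum_w\omega(w)=2$.

(4) Suppose that $g_i=0$ for $i>d$. Let $\Delta_N$ be the truncation of $\Delta$ to words of length at most $N$. Then $\|\Delta-\Delta_N\|\le3^{-N(s-t)}$. The range of $\Phi_t\Delta_N$ consists of polynomials of degree at most $N$ in $d$ commuting elements, so it has dimension at most $(N+1)^d$.

Consequently, the singular values of the inclusion with index greater than $(N+1)^d$ are at most $3^{-N(s-t)}$. They are therefore $q$-summable for every $q>0$. ∎

### 4.2 Proof of the Transfer Theorem

We may assume that $p\le1$. Put
$$R^+:=R_{1+2/p},\qquad R^0:=R_{1+1/p},\qquad R^-:=R_1.$$
By Lemma 4.2, the inclusions $R^+\subseteq R^0\subseteq R^-$ are contractions in $\mathcal S_p$.

Let $e\in M_n(R)$ be an idempotent. It acts by left multiplication as a bounded idempotent on columns of length $n$ over each of these spaces. Let
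$$P^+(e)\subseteq P(e)\subseteq P^-(e)$$
be its ranges in $(R^+)^n$, $(R^0)^n$ and $(R^-)^n$. These are Hilbert spaces, and $eR^n$ is dense in each of them. The algebra $R$ acts on them by bounded right multiplications, and the two inclusions are contractions in $\mathcal S_p$.

Enumerate the pairs
$$(1,0),\ (0,1),\ (1,1),\ (1,g_1),\ (1,g_2),\ \dots$$
as $(c_j,d_j)_{j\ge1}$. Choose $t_j>0$ so that $\xi\mapsto t_j(\xi c_j,\xi d_j)$ is a contraction from $R^0$ to $R^0\oplus R^0$. These constants do not depend on $e$.

**Definition 4.3.** The system $\Sigma(e)$ has
$$E_0=P^+(e)\oplus P^+(e),\qquad K=P(e)\oplus P(e),\qquad L=P^-(e)\oplus P^-(e),$$
with $S_0$ and $J$ the inclusions. For $j\ge1$, it has
$$E_j=P^+(e),\qquad S_j\xi=t_j(\xi c_j,\xi d_j).$$
We put $T_e:=T_{\Sigma(e)}$.

One of $c_j,d_j$ equals $1$. So $S_j$ is injective, and the closure of its range is
$$W_j(e)=\{(\xi c_j,\xi d_j):\xi\in P(e)\}\qquad(j\ge1).\tag{6}$$
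These subspaces are the two coordinate subspaces, the diagonal, and the graphs of right multiplication by the generators.

*Proof of Theorem 2.* For $j\ge1$, the map $S_j$ is the inclusion $P^+(e)\to P(e)$ followed by a contraction. The maps $S_0$ and $J$ are direct sums of two inclusions. Hence $T_e\in\mathcal S_p$ by Proposition 3.7(3). In the commutative, finitely generated case, the same argument with Lemma 4.2(4) gives $T_e\in\mathcal S_q$ for all $q>0$.

(1) The system $\Sigma(e\oplus f)$ is isomorphic to $\Sigma(e)\oplus\Sigma(f)$ by a permutation of coordinates. Apply Proposition 3.7.

(2) Let $e=ab$ and $f=ba$ over $R$. Then $be=fb$ and $af=ea$. Left multiplication by $b$ therefore gives bounded maps
$$P^+(e)\to P^+(f),\qquad P(e)\to P(f),\qquad P^-(e)\to P^-(f),$$
whose inverses are given by left multiplication by $a$. These maps commute with the inclusions and with right multiplications. The same map is used on every $E_j$ with $j\ge1$, so the uniform bound in Definition 3.5 holds. Thus $\Sigma(e)$ and $\Sigma(f)$ are isomorphic, and $T_e\sim T_f$.

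(3) Let $e\in M_n(R)$ and $f\in M_m(R)$, and suppose that $T_e\sim T_f$. By Proposition 3.4 and Theorem 1, a similarity induces an invertible map between the cells
$$\mathsf C(T_e)=P(e)\oplus P(e)\quad\text{and}\quad\mathsf C(T_f)=P(f)\oplus P(f)$$
that carries each $W_j(e)$ onto $W_j(f)$. By (6) and Lemma 3.8, this map is $Z\oplus Z$, where $Z:P(e)\to P(f)$ is invertible and commutes with right multiplication by every $g_i$. Hence $Z$ and $Z^{-1}$ are maps of right $R$-modules.

Let $\delta_1,\dots,\delta_n$ be the standard columns in $R^n$. Let $b$ be the $m\times n$ matrix over $\mathfrak B$ with columns $Z(e\delta_1),\dots,Z(e\delta_n)$. For $\xi\in R^n$ we have $e\xi=\sum_l(e\delta_l)\xi_l$, and so
$$Z(e\xi)=b\xi.$$
Both sides are continuous in $\xi$ as maps from $(R^0)^n$ to $\mathfrak B^m$. The identity therefore holds for all $\xi\in(R^0)^n$.

In the same way, there is an $n\times m$ matrix $a$ over $\mathfrak B$ with $Z^{-1}(f\eta)=a\eta$ for all $\eta\in(R^0)^m$. Take $\eta=b\delta_l$. It lies in $P(f)$, so $f\eta=\eta$ and
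$$ab\,\delta_l=Z^{-1}(b\delta_l)=Z^{-1}Z(e\delta_l)=e\delta_l.$$
Thus $ab=e$. By symmetry $ba=f$, so $e\approx_{\mathfrak B}f$. ∎

## 5 Kaplansky's Test Problems

We now apply Theorem 2. Section 5.1 gives the counterexamples, Section 5.2 treats general relations between direct sums, and Section 5.3 shows that the exponent $3$ cannot be lowered.

### 5.1 Counterexamples

**Theorem 3** (Failure of the test problems). *For every integer $r\ge1$ and every $p>0$, there is an operator $T\in\mathcal S_p$ with $T^3=0$ such that, for all $m,n\ge1$,*
$$T^{(m)}\sim T^{(n)}\iff m\equiv n\pmod r.$$
*In particular, (K1) and (K2) both fail for a single pair of cube-zero operators in $\mathcal S_p$.*

*Proof.* Let $\mathfrak B=\mathcal O_{r+1}$, and let $R$ be generated by the elements $v_i$ and $v_i^*$. Let $T$ be the operator that Theorem 2 assigns to the unit of $R$. Then $T^{(n)}\sim T_{1_n}$.

By (2), the row $(v_1,\dots,v_{r+1})$ and its adjoint column give $1_1\approx_R1_{r+1}$. So $T\sim T^{(r+1)}$, and hence $T^{(n)}\sim T^{(n+r)}$ for all $n\ge1$.

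Conversely, if $T^{(m)}\sim T^{(n)}$, then $1_m\approx_{\mathfrak B}1_n$. Thus $(m-n)[1]=0$ in $K_0(\mathcal O_{r+1})$, and $r$ divides $m-n$ by Proposition 2.1.

For the last assertion, take $r=2$, $A=T$ and $B=T^{(2)}$. Then
$$B=A\oplus T,\qquad A\sim B\oplus T,\qquad A\oplus A\sim B\oplus B,$$
but $A\not\sim B$. ∎

**Remark 5.1** (Dimensions do not suffice). In this example, $T$ and $T^{(2)}$ have the same four nonzero cell positions, and all these cells are infinite-dimensional. So the two operators have the same numerical diagram. They are distinguished by the subspaces inside the cell at $(2,1)$.

**Remark 5.2** (Rate of decay). The operator in Theorem 3 cannot lie in all Schatten classes at once, unless it is zero. Indeed, $T\sim T^{(r+1)}$ gives a constant $c>0$ with
$$s_{(r+1)k}(T)\ge c\,s_{(r+1)k}(T^{(r+1)})=c\,s_k(T).$$
Hence $s_{(r+1)^j}(T)\ge c^js_1(T)$, and the singular values decay at most polynomially.

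For (K2) alone there is no such restriction, and $K$-theory can be avoided.

**Proposition 5.3.** *There are cube-zero operators $A,B\in\bigcap_{q>0}\mathcal S_q$ with $A\oplus A\sim B\oplus B$ and $A\not\sim B$.*

*Proof.* We use the tautological line bundle of the real projective plane. Let $\mathfrak B$ be the algebra of even continuous complex functions on the unit sphere $S^2\subseteq\mathbb R^3$. Let $R$ be generated by the products $x_ix_j$ of coordinates. Regard $x$ as a column, and put
$$e=xx^{\mathsf T}\in M_3(R),\qquad\sigma(x)=\begin{pmatrix}x_1&x_2-ix_3\\x_2+ix_3&-x_1\end{pmatrix}.$$
Then $\sigma(x)^2=1_2$. The Kronecker products $a=\sigma(x)\otimes x$ and $b=\sigma(x)\otimes x^{\mathsf T}$ have entries in $R$, and they satisfy $ab=e\oplus e$ and $ba=1_2$. So $e\oplus e\approx_R1_2$.

Suppose that $e=a'b'$ and $b'a'=1$ for a column $a'$ and a row $b'$ over $\mathfrak B$. Then $a'$ vanishes nowhere, and $a'=ea'=x\varphi$ with $\varphi=x^{\mathsf T}a'$. Thus $\varphi:S^2\to\mathbb C$ is odd, continuous and nowhere zero. This contradicts the Borsuk–Ulam theorem.

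Hence $e\not\approx_{\mathfrak B}1_1$. By Theorem 2, we may take $A=T_e$ and $B=T_{1_1}$. ∎

### 5.2 General Relations Between Direct Sums

Each test problem asks whether a certain implication holds in the monoid $\mathsf{Sim}$. The next result transfers all questions of this kind to Banach algebras.

**Theorem 4** (Realizable monoids). *For a countable commutative monoid $M$, the following are equivalent.*

1. *$M$ embeds in $\mathsf{Sim}$.*
2. *$M$ embeds in $V(\mathfrak B)$ for some unital Banach algebra $\mathfrak B$.*
3. *For every $p>0$, $M$ embeds in the monoid of similarity classes of cube-zero operators in $\mathcal S_p$.*

*Proof.* We may assume that $M\ne0$. Clearly (3) implies (1).

Assume (1), and choose representatives $A_\alpha$ on spaces $H_\alpha$, for $\alpha\in M$. Let $\mathfrak B$ consist of the bounded operators $X$ on $\bigoplus_\alpha H_\alpha$ whose matrix entries satisfy
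$$X_{\beta\alpha}A_\alpha=A_\beta X_{\beta\alpha}.$$
This space is norm closed and contains the identity. It is closed under products, because the entries of a product are strongly convergent sums of products of entries.

The coordinate projections $e_\alpha$ lie in $\mathfrak B$. A similarity between $A_\alpha\oplus A_\beta$ and $A_{\alpha+\beta}$, together with its inverse, gives $e_\alpha\oplus e_\beta\approx_{\mathfrak B}e_{\alpha+\beta}$. If $e_\alpha=ab$ and $e_\beta=ba$ in $\mathfrak B$, then $b_{\beta\alpha}$ is an invertible intertwiner of $A_\alpha$ and $A_\beta$, so $\alpha=\beta$. This proves (2).

Assume (2), and choose idempotents $e_\alpha$ representing the elements of $M$, with $e_0=0$. For each pair $\alpha,\beta$, choose matrices implementing $e_\alpha\oplus e_\beta\approx_{\mathfrak B}e_{\alpha+\beta}$. Let $R$ be the unital algebra generated by the entries of all these idempotents and matrices. It is countably generated.

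By parts (1) and (2) of Theorem 2, the map $\alpha\mapsto[T_{e_\alpha}]$ is additive. It sends $0$ to the operator on the zero space, and it is injective by part (3). This proves (3). ∎

For example, every countable monoid of isomorphism classes of complex vector bundles over a compact Hausdorff space is realized by trace-class cube-zero operators.

### 5.3 Algebraic Operators

We now determine exactly which polynomial identities force affirmative answers.

**Theorem 5** (Sharp threshold). *Let $\pi$ be a nonconstant complex polynomial. The following are equivalent.*

1. *(K1) has an affirmative answer whenever $\pi(A)=0$ and $\pi(B)=0$.*
2. *(K2) has an affirmative answer whenever $\pi(A)=0$ and $\pi(B)=0$.*
3. *Every root of $\pi$ has multiplicity at most two.*

The proof uses a known classification. Call operators $D,D'$ *equivalent* if $XD=D'Y$ for some invertible $X,Y$. For an operator $D$ and $i\in\mathbb Z$, let $\mu_i(D)\in\{0,1,\dots,\infty\}$ be the rank of the spectral projection of $|D|$ for the interval $(2^{-i-1},2^{-i}]$. Write $D\preceq D'$ if there is an integer $k\ge0$ such that
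$$\sum_{i=m}^n\mu_i(D)\le\sum_{i=m-k}^{n+k}\mu_i(D')\qquad\text{for all }m\le n.\tag{7}$$

**Proposition 5.4** (Köthe; see [FW71, Section 3]). *Two positive injective operators $D,D'$ are equivalent if and only if $D\preceq D'$ and $D'\preceq D$.*

A proof is included in Appendix A. For $T^2=0$, put $\zeta(T):=\dim\big(\ker T\ominus\overline{\operatorname{ran}T}\big)$.

**Lemma 5.5.** *Let $T^2=0$ and $T'^2=0$. Then $T\sim T'$ if and only if $\zeta(T)=\zeta(T')$, $T\preceq T'$ and $T'\preceq T$.*

*Proof.* The cells of the chain $\overline{\operatorname{ran}T}\subseteq\ker T\subseteq H$ are
$$\overline{\operatorname{ran}T},\qquad\ker T\ominus\overline{\operatorname{ran}T},\qquad(\ker T)^\perp.$$
With respect to them, the only possibly nonzero block of $T$ is $\widehat T:(\ker T)^\perp\to\overline{\operatorname{ran}T}$.

By Lemma 3.2, a similarity between $T$ and $T'$ induces invertible maps $X_1,X_2,X_3$ between the three cells, and these satisfy $X_1\widehat T=\widehat{T'}X_3$. Conversely, any three such maps form a block diagonal similarity. So $T\sim T'$ exactly when $\zeta(T)=\zeta(T')$ and $\widehat T$ is equivalent to $\widehat{T'}$.

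By polar decomposition, $\widehat T$ is equivalent to the restriction of $|T|$ to $(\ker T)^\perp$. Now apply Proposition 5.4. ∎

*Proof of Theorem 5.* Suppose that $\lambda$ is a root of multiplicity at least three. Adding $\lambda I$ to the counterexample of Theorem 3 shows that (1) and (2) both fail.

Now assume (3). If $\pi(A)=0$, the underlying space is the topological direct sum of the spaces $\ker(A-\lambda)^2$ over the roots $\lambda$ of $\pi$. This decomposition is compatible with similarities and direct sums. It therefore suffices to treat operators with square zero.

The quantities $\zeta$ and $\mu_i$ are additive under direct sums. If $A\sim B\oplus C$ with $A^2=0$, then $C^2=0$, and Lemma 5.5 gives $\zeta(B)\le\zeta(A)$ and $B\preceq A$. Under the hypothesis of (K1), the reverse relations hold as well. Hence $A\sim B$.

Under the hypothesis of (K2), Lemma 5.5 gives $2\zeta(A)=2\zeta(B)$. It also gives the inequalities (7) for $A$ and $B$, in both directions, with both sides doubled. Cancelling the factor $2$ and applying Lemma 5.5 again gives $A\sim B$. ∎

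## 6 Discussion

The operator $T_\Sigma$ comes from a persistence module $H_1\to K\oplus H_2\to H_3$, and the similarities constructed in Proposition 3.7 respect these three terms. So Theorem 3 also holds for three-term persistence modules of Hilbert spaces, up to bounded isomorphism. Such modules cannot be classified by additive cardinal multiplicities, as finite-dimensional persistence modules are.

Theorem 4 does not give an intrinsic description of the countable submonoids of $\mathsf{Sim}$. They must be conical, meaning that $\alpha+\beta=0$ implies $\alpha=\beta=0$. We do not know whether this condition is sufficient.

Two restricted forms of the test problems are also not settled here. One is (K1) for operators that lie in every Schatten class. The other is (K2) for strongly irreducible operators, that is, operators commuting with no nontrivial idempotent.

## Appendix A: Details from Section 5.3

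*Proof of Proposition 5.4.* Suppose that $XD=D'Y$ with $X,Y$ invertible. Fix $m\le n$ and $k\ge0$. Let $E$ be the spectral subspace of $D$ for $(2^{-n-1},2^{-m}]$, and let $E'$ be that of $D'$ for $(2^{-n-k-1},2^{-m+k}]$.

Suppose that a unit vector $x\in E$ satisfies $Yx\perp E'$. Write $Yx=y_-+y_+$, where $y_-$ and $y_+$ lie in the spectral subspaces of $D'$ below and above the interval defining $E'$. From $D'Yx=XDx$ we get
$$\|y_+\|\le2^{-k}\|X\|.$$
From $DY^{-1}y_-=X^{-1}D'y_-$ we get
$$\|\operatorname{proj}_EY^{-1}y_-\|\le2^{-k}\|X^{-1}\|\,\|Y\|.$$
Since $x=\operatorname{proj}_EY^{-1}(y_-+y_+)$, it follows that
$$2^k\le\|X\|\,\|Y^{-1}\|+\|X^{-1}\|\,\|Y\|.$$
Choose $k$ so large that this inequality fails. Then $\operatorname{proj}_{E'}Y$ is injective on $E$ for all $m\le n$, which is (7). By symmetry, $D'\preceq D$ as well.

Conversely, suppose that (7) holds in both directions with the same $k$. Choose an orthonormal basis in each dyadic spectral subspace of $D$, and say that the vectors chosen for $(2^{-i-1},2^{-i}]$ have *level* $i$. Up to an invertible factor, $D$ is the diagonal operator with entry $2^{-i}$ at level $i$. Do the same for $D'$.

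We construct an injection from the first basis to the second that changes levels by at most $k$. A vector whose level is within $k$ of an infinite level of $D'$ can be sent to such a level, and there is room for all these vectors. Each remaining vector has finitely many possible images, none of them in an infinite level.

Given finitely many of the remaining vectors, split the union of their allowed levels into maximal intervals. Applying (7) to each interval verifies Hall's condition. The locally finite version of Hall's marriage theorem now completes the injection.

There is also such an injection in the opposite direction. The Cantor–Bernstein construction gives a bijection between the bases that changes levels by at most $k$. Under the corresponding unitary, the two diagonal operators differ by an invertible diagonal factor. Hence $D$ and $D'$ are equivalent. ∎
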